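\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BE}{{\mathbb{E}}}
\newcommand{\gc}{\gamma}
\newcommand{\gd}{\delta}
\newcommand{\gL}{\Lambda}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rems}[prop]{Remarks}
\newtheorem{clm}[prop]{Claim}

\begin{document}


\title{On surface groups mapping onto finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group with $d$ generators. We show that the stable range in the Livingston--Dunfield--Thurston classification of epimorphisms from surface groups onto $G$ is $O(\log|G|)$, and is at most $4d+4$ when $G$ is soluble. We also show that every element of $[G,G]$ is a product of $d+c$ commutators, where $c$ is an absolute constant which can be taken to be $1$ when $G$ is soluble. The first bounds are sharp up to a constant factor, and the last up to the additive constant.
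\end{abstract}

An epimorphism from a closed oriented surface group onto a finite group $G$ carries the fundamental class to an element of $H_2(G,\BZ)$. C. Livingston \cite{Li} showed that this element determines the epimorphism, up to a mapping class, once enough trivial handles are added. N. Dunfield and W. Thurston \cite{DT} deduced that no handles need to be added when the genus is large, but their proof does not say how large. A related problem is to find the number of commutators needed to express the elements of $[G,G]$ when $G$ has $d$ generators. The best upper bounds that we know of are cubic in $d$, due to N. Nikolov and D. Segal \cite{NS}, and quadratic for soluble groups, due to Segal \cite{Se}. In this note we find the worst case order of magnitude in the first problem, and solve the second up to an additive constant.

We start from an idea of T. Gelander \cite{Ge}: when some entries of a tuple already generate the group, Nielsen transformations can carry a spare entry to any prescribed place. On a surface the corresponding moves also disturb the generating entries. We control this disturbance one chief factor at a time, and so turn a spare handle into a trivial one. For the commutator width of non-soluble groups we keep the division into generating and spare handles, and replace the moves by a character count.

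\section{The stable range}

Let $\pi_g$ be the fundamental group of the closed oriented surface $\Sigma_g$, and let $\Aut^+(\pi_g)$ be its group of orientation preserving automorphisms. We write $\Rad(G)$ for the largest soluble normal subgroup of $G$.

\begin{thm}\label{thm1}
Let $G$ be a finite group which can be generated by $d\ge1$ elements, and let
$$
 g\ge 4d+4+39\log_2|G/\Rad(G)|.
$$
Then $\rho\mapsto\rho_*[\Sigma_g]$ induces a bijection from the set of $\Aut^+(\pi_g)$--orbits in $\Epi(\pi_g,G)$ onto $H_2(G,\BZ)$.
\end{thm}

For example, $g\ge 43\log_2|G|+4$ suffices for every $G$, and $g\ge 12$ suffices for every $2$--generated soluble group, whatever its order. For the group $(\BZ/5)^d$ the conclusion fails whenever $g<d$ (see \S\ref{example}). Results in small genus were obtained by Edmonds \cite{Ed} for abelian groups and for certain metacyclic groups. The soluble case is a surface analogue of a theorem of Dunwoody \cite{Du} on Nielsen transformations.

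We will use Livingston's theorem in the following form (\cite{Li}, see also \cite[\S6]{DT}): two epimorphisms $\pi_g\to G$ with the same class in $H_2(G,\BZ)$ lie in one orbit after sufficiently many handles, mapped trivially to $G$, are added to both.

\subsection{Product replacement on a surface}
Write $[a,b]=aba^{-1}b^{-1}$ and ${}^zx=zxz^{-1}$. A \emph{handle} is a pair $(a,b)\in G^2$, and $\iota=(1,1)$ is the trivial handle. A \emph{tuple of genus $g$} is a sequence $X=(a_1,b_1)\cdots(a_g,b_g)$ of handles. We multiply tuples by concatenation, and set
$$
 \zeta(X)=[a_1,b_1]\cdots[a_g,b_g].
$$
Let $A_g$ be the group of automorphisms of $F_{2g}$ which fix the word $\zeta$. It acts on tuples of genus $g$ by substitution, preserving $\zeta(X)$ and the subgroup $\langle X\rangle$. We write $X\sim Y$ for tuples in the same orbit; this relation is compatible with concatenation.

Recall from \cite{FM} that $A_g$ is the mapping class group of the genus $g$ surface with one boundary component. It is generated by Lickorish's twists, each of which involves at most two consecutive handles, and it maps onto $\Aut^+(\pi_g)$. Thus Theorem \ref{thm1} is a statement about equivalence classes of generating tuples with $\zeta(X)=1$.

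The following substitutions are invertible and fix $\zeta$.

\begin{enumerate}
\item[(M1)] A handle $(a,b)$ may be replaced by $(ab,b)$, by $(a,ba)$, or by ${}^{ba}(a^{-1},b^{-1})$. The first entry of the last one is $ba^{-1}b^{-1}$.

\item[(M2)] $XY\sim({}^{\zeta(X)}Y)X$, \ $XY\sim Y({}^{\zeta(Y)^{-1}}X)$, \ and $X\sim{}^{\zeta(X)}X$.

\item[(M3)] $(a,b)(a',b')\sim(a,tb)(ta',b')$, where $t=ba^{-1}b^{-1}\cdot a'b'a'^{-1}$.
\end{enumerate}
For (M3), note that $\zeta=atb'^{-1}$ and that the substitution fixes $t$.

By (M2), any given handle can be brought unchanged to any position, and a tuple with $\zeta=1$ commutes with every tuple up to equivalence. In (M3) we have $ta'=ba^{-1}b^{-1}a'b'$. Combining this with (M1) on both handles, we obtain:

\begin{enumerate}
\item[(M4)] Some element of $A_2$ takes $(a,b)(a',b')$ to a tuple whose third entry is $aa'$.
\end{enumerate}

Consider now tuples $x\,(a,b)$, where $x=(x_1,\ldots,x_{2n})$ has genus $n\ge1$. Let $F$ be the free group on the letters $x_i$, and put $u=aba^{-1}$. Call $P\in A_{n+1}$ a \emph{push} if it has the form
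$$
 x\,(a,b)\mapsto x'\,(wa,b),
$$
where $x_i'$ and $w$ are words in $x$ and $u$, and $x_i'$ reduces to $x_i$ when $u$ is erased. Let $\gc_P\in F$ be the word obtained by erasing $u$ from $w$. Topologically, one foot of the last handle is dragged along the loop $\gc_P$. If $PQ$ means that $Q$ is applied first, then a product of pushes is a push and $\gc_{PQ}=\gc_P\gc_Q$.

\begin{lem}\label{lem:push}
There is a group $\mathcal P$ of pushes such that $P\mapsto\gc_P$ maps $\mathcal P$ onto $F$. In particular,
\begin{equation}\label{eq:spare}
 x\,(a,1)\sim x\,(za,1)\qquad\text{for every } z\in\langle x\rangle.
\end{equation}
\end{lem}

\begin{proof}
Apply (M3) to the last two handles, and then multiply $b_n$ on the right by $a_n$. This move and its inverse are pushes, and the word attached to it is $b_na_n^{-1}b_n^{-1}$. Conjugates of pushes by $A_n$ are pushes, and we let $\mathcal P$ be the group generated by the conjugates of this one. The image of $\mathcal P$ in $F$ contains the $A_n$--orbit of $b_na_n^{-1}b_n^{-1}$. By (M1) and (M2) this orbit contains every $a_j$ and every $a_jb_j$, so the image is $F$. When $b=1$ we have $u=1$, which gives \eqref{eq:spare}.
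\end{proof}

The move \eqref{eq:spare} is the surface version of the move used in \cite{Ge}. We will need it also when $b\neq1$.

\subsection{The soluble case}
We begin with a standard count.

\begin{lem}\label{lem:complements}
Let $M$ be an abelian minimal normal subgroup of a $d$--generated finite group $G$, and let $x$ be a tuple which generates $G$ modulo $M$. Among the tuples congruent to $x$ modulo $M$, fewer than $|M|^d$ fail to generate $G$.
\end{lem}

\begin{proof}
A tuple which fails generates a complement of $M$, and each complement contains exactly one tuple congruent to $x$. If $s_1,\ldots,s_d$ generate $G$, a complement is determined by the elements which it has in the cosets $Ms_i$, and these cannot be $s_1,\ldots,s_d$ themselves.
\end{proof}

\begin{prop}\label{prop:abelian}
Let $M$ be an abelian minimal normal subgroup of a $d$--generated finite group $G$. Suppose that $x\,(a,b)$ generates $G$, that $a,b\in M$, and that $x$ has genus $n\ge d+1$. Then $x\,(a,b)\sim y\,\iota$ for some $y$.
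\end{prop}

\begin{proof}
If $a=b=1$ there is nothing to prove, so by (M1) we may assume $b\ne1$. The tuple $x$ defines an epimorphism $F\to G/M$; let $R$ be its kernel. It makes $M$, written additively, a simple module over $\gL=\BZ[F]$.

The tuples congruent to $x$ modulo $M$ are the tuples $\gd x=(\gd_ix_i)$ with $\gd\in M^{2n}$. We view $\gd$ as a cocycle $F\to M$, so that $v(\gd x)=\gd(v)\,v(x)$ for every word $v$. The group $\mathcal P_0=\{P\in\mathcal P:\gc_P\in R\}$ permutes the finite set of tuples $(\gd x)\,(c,b)$ with $c\in M$, and on all of them $u=b$.

Let us write this action down. The abelianized normal closure of $u$ in $F*\langle u\rangle$ is the free module $\gL u$. For $P\in\mathcal P_0$, let $\lambda_iu$ be the class of $x_i'x_i^{-1}$ in it. Put $\gd_P=(\lambda_ib)_i$ and $f(P)=w(x,b)\in M$. Then $P$ acts by
$$
 (\gd,c)\mapsto\big(\gd+\gd_P,\ c+f(P)+\gd(\gc_P)\big).
$$
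Consequently
\begin{equation}\label{eq:quadratic}
 \gd_{PQ}=\gd_P+\gd_Q,\qquad f(PQ)=f(P)+f(Q)+\gd_Q(\gc_P).
\end{equation}

\begin{clm}\label{clm:W}
The group $W=\{\gd_P:P\in\mathcal P_0\}$ has order at least $|M|^{2n-d}$.
\end{clm}

Indeed, a push satisfies the identity $\zeta(x')\,wuw^{-1}=\zeta(x)\,u$. Reading it in $\gL u$ gives
$$
 \sum_i(\partial_i\zeta)\lambda_i=\zeta(1-\gc_P),
$$
where the Fox derivatives $\partial_i\zeta$ belong to the augmentation ideal $I$ of $\gL$. Define
$$
 \Theta:M^{2n}\to I\otimes_\gL M,\qquad \Theta(\gd)=\sum_i\partial_i\zeta\otimes\gd_i.
$$
For $v\in F$, $\gc\in R$ and $\xi\in M$ we have $v(1-\gc)\otimes\xi=(1-\gc)\otimes\xi$, because the difference is $(v-1)\otimes(1-\gc)\xi=0$. It follows that $\Theta(\gd_P)=(1-\gc_P)\otimes b$. It also follows that
$$
 (1-v\gc v^{-1})\otimes b=(1-\gc)\otimes v^{-1}b.
$$
Since $b$ generates the module $M$, the group $\Theta(W)$ contains $(1-\gc)\otimes M$ for every $\gc\in R$. The quotient of $I\otimes_\gL M$ by these subgroups is $\bar I\otimes_\gL M$, where $\bar I$ is the augmentation ideal of $\BZ[G/M]$. Now $I$ is a free right module of rank $2n$, while $\bar I$ is generated by $d$ elements. Hence $|\Theta(W)|\ge|M|^{2n}/|M|^d$, as claimed.

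\medskip

Choose $P$ and $Q$ independently and uniformly in the finite permutation group induced by $\mathcal P_0$. All terms in \eqref{eq:quadratic} depend only on these permutations, and $\gd_Q$ is uniform in $W$. The cocycles vanishing on $R$ come from $G/M$, so there are at most $|M|^d$ of them. Since $2n-2d\ge2$, Claim \ref{clm:W} and Lemma \ref{lem:complements} give
\begin{equation}\label{eq:bad}
 \Pr\big(\gd_Q(R)=0\big)\le|M|^{-2},\qquad
 \Pr\big(\langle\gd_Qx\rangle\ne G\big)<|M|^{-2}.
\end{equation}
If $\gd_Q(R)\neq0$, then $\gd_Q$ restricts to a homomorphism from $R$ onto $M$, since its image is a submodule. So for a non-trivial character $\psi$ of $M$,
$$
 \big|\BE\,\psi(f(P))\big|^2=\BE\,\psi\big(f(PQ)-f(P)\big)
 =\BE_Q\Big[\psi(f(Q))\,\BE_P\,\psi\big(\gd_Q(\gc_P)\big)\Big]\le|M|^{-2}.
$$
By Fourier inversion,
$$
 \Pr\big(f(P)=-a\big)\ge\frac1{|M|}\Big(1-\frac{|M|-1}{|M|}\Big)=|M|^{-2}.
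$$
Comparing with \eqref{eq:bad}, we find $P$ such that $f(P)=-a$ and $y=\gd_Px$ generates $G$. Returning to multiplicative notation, $P$ takes our tuple to $y\,(1,b)$. Finally, $y\,(1,b)\sim y\,(b,1)\sim y\,\iota$ by (M1) and \eqref{eq:spare}.
\end{proof}

By induction on the order, every generating tuple of genus at least $d+2$ in a $d$--generated finite soluble group is therefore equivalent to one which ends with $\iota$.

\subsection{Finding a trivial handle in an arbitrary finite group}
The pigeonhole argument of \cite{DT} produces a trivial handle when the genus is of the order of $|G|$. To reach logarithmic genus we use an entropy increment, of the kind familiar from finite versions of de Finetti's theorem.

\begin{lem}\label{lem:entropy}
Let $G$ be a finite group and $r_0=\lfloor 8\ln|G|\rfloor+1$. Every tuple of genus at least $2r_0$ is equivalent to one which ends with a handle of the form $(a,1)$.
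\end{lem}

\begin{proof}
For a tuple $Y$, let $\mu_Y$ be the distribution of the entry $a_j$ of a uniformly chosen member of its equivalence class. By (M2) it does not depend on $j$.

Let $X$ be uniform in the given class, and let $\mu_r$ be the random measure attached in this way to the first $r$ handles of $X$. Write $h$ for Shannon entropy, and put $\Delta_r=\BE\,h(\mu_{r+1})-\BE\,h(\mu_r)$. Since $\Delta_1+\cdots+\Delta_{r_0}\le\ln|G|$, there is $r\le r_0$ with $\Delta_r<1/8$.

Given the $A_{r+1}$--orbit of $X$, both $a_r$ and $a_ra_{r+1}$ have law $\mu_{r+1}$; for the second we use (M4). Given the smaller $A_r$--orbit, their laws are $\mu_r$ and its right translate $\mu_ra_{r+1}$. Thus each of these two measures has conditional mean $\mu_{r+1}$, and they have the same entropy. So the expected relative entropy of each with respect to $\mu_{r+1}$ is $\Delta_r$. Pinsker's inequality gives
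\begin{equation}\label{eq:pinsker}
 \BE\,\|\mu_ra_{r+1}-\mu_r\|_1\le2\sqrt{2\Delta_r}<1.
\end{equation}

Let $Y$ consist of the first $r$ handles of $X$, and $Y'$ of the next $r$. Set
$$
 \epsilon(Y,Y')=\sum_{\tau\in G}\mu_{Y'}(\tau)\,\|\mu_Y\tau-\mu_Y\|_1.
$$
Averaging over the class of $Y'$, we can rewrite \eqref{eq:pinsker} as $\BE\,\epsilon(Y,Y')<1$. Put $z=\zeta(Y)$. By (M2), the pair $({}^zY',Y)$ has the same law as $(Y,Y')$, and
$$
 \epsilon({}^zY',Y)=\epsilon(Y',{}^{z^{-1}}Y)=\epsilon(Y',Y).
$$
We may therefore fix $X$ with $\epsilon(Y,Y')+\epsilon(Y',Y)<2$.

Write $\mu=\mu_Y$ and $\nu=\mu_{Y'}$, and let a check denote the image of a measure under inversion. Then
$$
 \|\mu-\mu*\check\nu\|_1\le\epsilon(Y,Y'),\qquad
 \|\mu*\check\nu-\check\nu\|_1=\|\nu*\check\mu-\nu\|_1\le\epsilon(Y',Y).
$$
Hence $\|\mu-\check\nu\|_1<2$, and the supports of $\mu$ and $\check\nu$ meet. Moving $Y$ and $Y'$ separately, we can arrange that $a_ra_{r+1}=1$. Now (M4) produces a handle $(1,b)$. We change it to $(b,1)$ by (M1) and bring it to the end.
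\end{proof}

For the rest of this section, $G$ and $d$ are as in Theorem \ref{thm1} and
$$
 m=d+2+\lfloor13\log_2|G/\Rad(G)|\rfloor.
$$

\begin{prop}\label{prop:destab}
Every generating tuple of genus at least $m$ is equivalent to one of the form $y\,\iota$.
\end{prop}

\begin{proof}
Suppose first that $\Rad(G)=1$, and let $k=\lfloor\log_2|G|\rfloor+1$. Since $16\ln2+1<13$, we have $m\ge2r_0+k-1$. So we can apply Lemma \ref{lem:entropy} $k$ times, obtaining handles $(z_1,1),\ldots,(z_k,1)$. As $2^k>|G|$, some $z_i$ lies in the group generated by the preceding ones. We bring this handle to the end and make it trivial by \eqref{eq:spare}.

If $\Rad(G)\ne1$, choose a minimal normal subgroup $M$ of $G$ inside it. By induction on $|G|$, we can move the tuple so that its last handle lies in $M^2$. Proposition \ref{prop:abelian} then applies.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}
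It remains to show that trivial handles can be cancelled. For this we keep a generating set in reserve. Let $s_1,\ldots,s_d$ generate $G$, and put
$$
 Z=(s_1,1)\cdots(s_d,1).
$$
By \eqref{eq:spare}, $y\,\iota^d\sim yZ$ whenever $y$ generates $G$. Repeated use of Proposition \ref{prop:destab} now gives two facts.

\begin{enumerate}
\item[(a)] A generating tuple of genus at least $m+d-1$ is equivalent to $yZ$ for some generating tuple $y$.

\item[(b)] For every tuple $Y$ of genus $m$, generating or not, there is a tuple $Y'$ of genus $m-1$ with $YZ\sim Y'\iota Z$.
\end{enumerate}

An \emph{elementary replacement} in a tuple changes an interval $Y$ of at most $m$ consecutive handles to a tuple $Y_1$ of the same genus with $YZ\sim Y_1Z$. Let $\approx$ be the equivalence relation generated by these replacements. It is compatible with concatenation. Since the generators of $A_g$ involve at most two consecutive handles, and since $Z$ commutes with every tuple, we have
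\begin{equation}\label{eq:compare}
 U\sim U'\ \Longrightarrow\ U\approx U'\ \Longrightarrow\ UZ\sim U'Z.
\end{equation}

\begin{lem}\label{lem:cancel}
If $V$ and $V'$ have genus $n\ge3m-2$ and $V\iota\approx V'\iota$, then $V\approx V'$.
\end{lem}

\begin{proof}
Let $U$ have genus $n+1$. Suppose that $U=AYB$, where $Y$ has genus at most $m$ and $Y\approx Y'\iota$. We then call the $\approx$--class of $AY'B$ a \emph{reduction} of $U$ on the interval $Y$. Reductions on disjoint intervals coincide, because
$$
 AY_1'BY_2C\approx AY_1'BY_2'\iota C\approx AY_1'\iota BY_2'C\approx AY_1BY_2'C.
$$
Consider the first $m$ handles and the last $m$ handles of $U$. These two end intervals are disjoint, and each has a reduction by (b). Since $n+1\ge3m-1$, every interval of at most $m$ handles misses one of them. Hence all reductions of $U$ coincide.

An elementary replacement also misses one of the end intervals. Computing the reduction on that interval, we see that the reduction depends only on the $\approx$--class of $U$. The lemma follows, since the reduction of $V\iota$ is the class of $V$.
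\end{proof}

The hypothesis of the theorem gives $g\ge3m+d-2$. Let $X$ and $X'$ be generating tuples of genus $g$ with $\zeta=1$ and with the same class in $H_2(G,\BZ)$. By (a), $X\sim yZ\sim y\,\iota^d$ and $X'\sim y'Z\sim y'\iota^d$, where $y$ and $y'$ generate $G$ and have genus $g-d\ge3m-2$. In particular $y$ and $y'$ have the same homology class. By Livingston's theorem, $y\,\iota^k\sim y'\iota^k$ for some $k$. Applying Lemma \ref{lem:cancel} $k$ times we get $y\approx y'$. Thus $X\sim X'$ by \eqref{eq:compare}.

Finally, every class in $H_2(G,\BZ)$ is represented by some tuple $Y$ with $\zeta(Y)=1$. The tuple $YZ$ represents the same class and generates $G$. By adding trivial handles, or removing them with Proposition \ref{prop:destab}, we bring its genus to $g$.\qed

\begin{rems}
(1) For simple groups our bound is logarithmic in $|G|$, and we do not know whether a constant would do. This would be a surface analogue of a weak form of Wiegold's conjecture; see \cite{Lu} for that conjecture.

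(2) Let $G$ be soluble, and write an element of $[G,G]$ as $\zeta(Y)$. Removing trivial handles from $YZ$ by Proposition \ref{prop:destab} expresses it as a product of at most $d+1$ commutators. So product replacement moves alone give the soluble case of the bound stated in the abstract.
\end{rems}

\section{The commutator width}

For non-soluble groups, the last remark gives a bound which grows with $|G/\Rad(G)|$. If we only ask for the existence of a short tuple, this dependence disappears.

\begin{thm}\label{thm2}
There is an absolute constant $c$ with the following property. Let $G$ be a finite group which can be generated by $d\ge1$ elements, and let $H$ be a normal subgroup. Then every element of $[H,G]$ can be written as
$$
 [a_1,b_1]\cdots[a_{d+c},b_{d+c}],\qquad a_i\in H,\quad b_i\in G,
$$
in such a way that the $a_i$ and $b_i$ together generate $G$. If $H$ is soluble, one can take $c=1$.
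\end{thm}

The bound in \cite[Theorem 1.6]{NS} is $12d^3+O(d^2)$, and the bound in \cite{Se}, for $H=G$ soluble, is $72d^2+46d$. At least $d$ commutators are needed in general when $d\ge2$, already for $p$--groups (see \S\ref{example}).

The plan of lifting a solution along a normal series, while preserving a generation condition, comes from \cite{Se} and \cite{NS}. Here both entries of each commutator are allowed to vary. A group of $d+1$ handles is responsible for generation, and a bounded number of spare handles deal with the non-abelian chief factors.

We will use a theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS}: for finite quasisimple groups $Q$, the sum $\sum_{\chi\ne1}\chi(1)^{-2}$ over the non-trivial irreducible characters tends to $0$ as $|Q|\to\infty$. This is our only use of the classification of finite simple groups. Every non-trivial irreducible character of such a group has degree at least $2$. Hence there is an integer $D\ge2$ such that
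\begin{equation}\label{eq:zeta}
 \sum_{\chi\ne1}\chi(1)^{2-2D}<1\qquad\text{for every finite quasisimple group } Q.
\end{equation}
We will prove the theorem with $c=D+1$.

\subsection{A character count}
The following is a twisted form of Frobenius' formula for the number of ways to write an element as a commutator.

\begin{lem}\label{lem:fourier}
Let $X$ be a tuple of genus $h$ in a finite group, and let $P$ be a subgroup normalized by its entries. For $\gd$ uniform in $P^{2h}$, put $t(\gd)=\zeta(\gd X)\zeta(X)^{-1}\in P$. Let $\pi$ be an irreducible unitary representation of $P$ of degree $n$. Then $\BE\,\pi(t)$ has operator norm at most $n^{-2h}$. It vanishes unless the character of $\pi$ is invariant under all entries of $X$.
\end{lem}

\begin{proof}
Suppose first that $X=(a,b)$. Put $u=aba^{-1}$ and $v=[a,b]a^{-1}$. Since $u^{-1}vu=a^{-1}$, we have $\langle u,v\rangle=\langle a,b\rangle$. Expanding,
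$$
 [xa,yb]\,[a,b]^{-1}=x\cdot{}^ay\cdot{}^{u}x^{-1}\cdot{}^{va}y^{-1}.
$$
So $t$ has the law of $x\,y\;{}^ux^{-1}\;{}^vy^{-1}$, with $x$ and $y$ uniform in $P$.

By Schur orthogonality, the average over $x$ vanishes unless there is a unitary $U$ with $\pi({}^ux)=U\pi(x)U^{-1}$ for all $x$. In that case it equals
$$
 n^{-1}\tr\big(\pi(y)U\big)\,U^{-1}\pi({}^vy)^{-1}.
$$
The average of this over $y$ vanishes unless there is a unitary $V$ with $\pi({}^vy)=V\pi(y)V^{-1}$ for all $y$. In that case it equals $n^{-2}U^{-1}VUV^{-1}$. This proves the lemma for $h=1$.

In general $t=\prod_i{}^{z_i}t_i$, where the $t_i$ are the independent variables attached to the single handles and $z_i=\prod_{j<i}[a_j,b_j]$. So $\BE\,\pi(t)$ is a product of $h$ operators of norm at most $n^{-2}$. If it is non-zero, the character is invariant under $a_1$ and $b_1$. It is then invariant under $z_2$, hence under $a_2$ and $b_2$, and so on.
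\end{proof}

We will combine this with the inversion formula
\begin{equation}\label{eq:inversion}
 \Pr(t=k)=\frac1{|P|}\sum_\pi n_\pi\tr\big(\pi(k)^{-1}\,\BE\,\pi(t)\big),
\end{equation}
where $n_\pi$ is the degree of $\pi$. By the lemma, the summand indexed by $\pi$ has absolute value at most $n_\pi^{2-2h}$.

\subsection{The proof of Theorem \ref{thm2}}
The inductive step is the following. Note that generation is tested modulo $N$, whereas the equation is tested modulo the smaller group $[N,G]$.

\begin{prop}\label{prop:step}
Let $G$ be a $d$--generated finite group, $M=N/R$ a chief factor of $G$, and $z\in G$. Let $X=X_1X_2$, where $X_1$ has genus $d+1$ and $X_2$ has genus $D$; if $M$ is abelian, $X_2$ may also be empty. Suppose that
$$
 \langle X_1\rangle N=G,\qquad \zeta(X)\equiv z\pmod{[N,G]}.
$$
Then the entries of $X$ can be multiplied by elements of $N$ so that
$$
 \langle X_1\rangle R=G,\qquad \zeta(X)\equiv z\pmod{[R,G]}.
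$$
\end{prop}

\begin{proof}
Dividing by $[R,G]$, we may assume that $R$ is central in $G$. Put $K=[N,G]$ and $C=[N,N]$. Multiplying entries by elements of $N$ does not change $\zeta(X)$ modulo $K$.

\medskip
\noindent\emph{The case where $M$ is abelian.} Here $M$ is an $\BF_p$--vector space and $C\le R$. Commutation defines a $G$--invariant alternating bilinear map $M\times M\to C$, so $C$ is an $\BF_p$--space as well. Composing with a non-zero functional on $C$ gives a non-zero invariant form on $M$, which is non-degenerate since $M$ is irreducible. The Pfaffian of this form is a homogeneous polynomial of degree $\frac12\dim M$ on the dual of $C$, with no non-trivial zero. By the Chevalley--Warning theorem, $|C|\le|M|^{1/2}$.

If $s_1,\ldots,s_d$ generate $G$, then $K/C$ is the product of the groups $[N/C,s_i]$, each of which is a quotient of $M$. Thus
$$
 |K|\le|M|^d\,|C|.
$$

We vary only $X_1$, and apply Lemma \ref{lem:fourier} with $P=N$ and $h=d+1$. We want $t(\gd)$ to equal $k=z\,\zeta(X)^{-1}\in K$. Since $\langle X_1\rangle N=G$, the linear characters which contribute to \eqref{eq:inversion} are exactly those of $N/K$. Together they contribute $1/|K|$.

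A non-linear irreducible character of $N$ lies over a character $\psi$ of $R$ which is non-trivial on $C$. The form $\psi([\cdot,\cdot])$ on $M$ is non-degenerate, so there is just one irreducible character over $\psi$, and its degree is $|M|^{1/2}$. Hence there are at most $|R|$ non-linear characters. Their total contribution has absolute value at most
$$
 \frac{|R|\,|M|^{1-h}}{|N|}=|M|^{-d-1}.
$$

By Lemma \ref{lem:complements}, the probability that $\gd X_1$ fails to generate $G$ modulo $R$ is less than $|M|^{d-2h}=|M|^{-d-2}$. If $C=1$ there are no non-linear characters, and the probability that both of our conditions hold is at least $|M|^{-d}-|M|^{-d-2}>0$. If $C\ne1$ then $|M|\ge4$, and this probability is at least
$$
 |M|^{-d}\big(|M|^{-1/2}-|M|^{-1}-|M|^{-2}\big)>0.
$$

\medskip
\noindent\emph{The case where $M$ is non-abelian.} Now $N=CR$, and $K=C$ is a central product of quasisimple groups, its components, which are permuted by $G$.

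Gasch\"utz's lemma \cite{Ga} says that in a $d$--generated finite group, a tuple of at least $d$ elements which generates modulo a normal subgroup is congruent to a generating tuple. Applying it in $G/R$, we arrange that $\langle X_1\rangle R=G$. We now leave $X_1$ fixed. It is enough to show that the map
$$
 t:K^{2D}\to K,\qquad t(\gd)=\zeta(\gd X_2)\zeta(X_2)^{-1},
$$
is onto.

For each orbit of $\langle X_2\rangle$ on the components, form the product of its members. These subgroups commute with each other, are normalized by $X_2$, and generate $K$. The element $t(\gd)$ is a product of $\langle X_2\rangle$--conjugates of the $\gd_i^{\pm1}$, so $t$ is multiplicative with respect to this decomposition. It therefore suffices to show that $t$ maps $P^{2D}$ onto $P$, where $P$ is one of these subgroups.

Let $Q$ be a component of $P$, and let $\ell$ be the number of components. An irreducible character of $P$ is a tensor product of irreducible characters of the components. If it is invariant under $X_2$, it is determined by its factor $\chi$ on $Q$, and its degree is $\chi(1)^\ell$. By \eqref{eq:inversion} and \eqref{eq:zeta}, every $k\in P$ satisfies
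$$
 |P|\Pr(t=k)\ge1-\sum_{\chi\ne1}\chi(1)^{\ell(2-2D)}>0.
$$
This completes the proof of the proposition.
\end{proof}

Now let $z\in[H,G]$, and let $s_1,\ldots,s_d$ generate $G$. Start with
$$
 X_1=(1,s_1)\cdots(1,s_d)\,\iota,\qquad X_2=\iota^D,
$$
omitting $X_2$ if $H$ is soluble. Then $X_1$ generates $G$, and $\zeta(X_1X_2)=1\equiv z$ modulo $[H,G]$. Choose normal subgroups $H=N_0>N_1>\cdots>N_q=1$ of $G$ whose successive quotients are chief factors, and apply Proposition \ref{prop:step} to each quotient in turn. At the end we have a generating tuple $X$ with $\zeta(X)=z$. Entries have only been multiplied by elements of $H$, so the first entry of each handle lies in $H$.\qed

\begin{rems}
(1) A Schur cover of $G$ is again $d$--generated, since its kernel $H_2(G,\BZ)$ lies in the Frattini subgroup. Applying Theorem \ref{thm2} to the cover, we see that every class in $H_2(G,\BZ)$ is represented by an epimorphism $\pi_g\to G$ as soon as $g\ge d+c$.

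(2) By compactness, Theorem \ref{thm2} also holds for topologically $d$--generated profinite groups, closed normal subgroups $H$, and the closure of $[H,G]$, with generation understood topologically.

(3) We have not computed $c$. The proof shows that $c=3$ works when all non-abelian composition factors of $H$ are sufficiently large.
\end{rems}

\subsection{Examples for the lower bounds}\label{example}
Suppose that $(a_1,b_1)\cdots(a_g,b_g)$ generates $V=\BF_5^d$ and that $\sum a_i\wedge b_i=0$ in $\Lambda^2V$. Evaluating linear functionals on the entries embeds $V^*$ as an isotropic subspace of the symplectic space $\BF_5^{2g}$. Hence $g\ge d$. In particular, the zero class in $H_2(V,\BZ)$ is not represented by an epimorphism when $g<d$. So the bounds $O(d)$ for soluble groups and $O(\log|G|)$ for all groups in Theorem \ref{thm1} have the right order.

For the commutator width, let $F$ be free of rank $d\ge2$, and let $\gc_3$ denote the third term of the lower central series. Let $U$ range over the normal subgroups of index $5$ in $F$, of which there are fewer than $5^d$. Put $\Phi(U)=U^5[U,U]$ and
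$$
 G=F\Big/\Big(F^5\gc_3(F)\cap\bigcap_U\Phi(U)\Big).
$$
This is a finite $5$--group, whose maximal subgroups are the images of the groups $U$.

Choose a basis of $F$ with all but one of its members in $U$. The Schreier generators of $U$ then show that, as a module over $F/U=\langle\tau\rangle$,
$$
 U/\Phi(U)\cong\BF_5\oplus\BF_5[\langle\tau\rangle]^{d-1}.
$$
The image of $\gc_3(F)$ in this module contains the image of $(\tau-1)^2$, which has dimension $3(d-1)\ge d$. So the image of each $\Phi(U)$ meets $\gc_3(G)$ in a subgroup of index at least $5^d$, and some $z\in\gc_3(G)$ lies in none of these subgroups.

Suppose that $z=\zeta(X)$, with $X$ of genus $g$. Then $X$ is not contained in a maximal subgroup, so it generates $G$. Passing to $F/F^5\gc_3(F)$, whose commutator subgroup is $\Lambda^2V$, we get $\sum a_i\wedge b_i=0$. Hence $g\ge d$.

Thus, for $d\ge2$, the largest commutator width of a $d$--generated finite soluble group is $d$ or $d+1$, and that of an arbitrary $d$--generated finite group lies between $d$ and $d+c$.

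\end{document}
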